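# Fixed Points in Unknown Smooth Geometries via Nested Regularized Anderson Mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fixed points of nonexpansive maps can be computed efficiently to high accuracy in a few special norms, but the problem is open for general norms. We consider all maps that do not increase some unknown strongly convex Lyapunov function with a Hölder continuous Hessian. We nest adaptively regularized Anderson mixing on trust regions of rapidly decreasing radii. The resulting deterministic method finds an $\epsilon$-fixed point in dimension $n$ with $(n\log\frac1\epsilon)^{O(\log\log\frac1\epsilon)}$ operations. We prove a matching lower bound, which rules out polynomial algorithms for this class, and we show that without Hölder continuity exponentially many evaluations are needed. As consequences, we obtain quasi-polynomial algorithms for nonexpansive maps in smooth, positively curved norms and for geodesically convex minimization on Hadamard manifolds.

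**Keywords** Anderson acceleration · Adaptive regularization · Nonmonotone trust region · Fixed-point complexity

## 1 Introduction

Equilibrium computation, dynamic programming and operator splitting all lead to an equation $g(x)=x$, where $g$ maps a closed convex set $X\subseteq\mathbb R^n$ into itself. Let $f(x):=g(x)-x$ be the residual. We seek an *$\epsilon$-fixed point*, that is, a point with $\|f(x)\|\le\epsilon$. If $g$ is nonexpansive in some norm, averaged iterations find one in a number of steps polynomial in $1/\epsilon$. This cost is exponential in the number of correct digits.

In the Euclidean norm, the ellipsoid method has a cost polynomial in $n$ and $\log(1/\epsilon)$ [20]. For $\ell_p$-norms, polynomially many evaluations of $g$ suffice [8, 15], although these works give no efficient way to compute the query points. Daskalakis, Farina and Zhang [10] obtain polynomial time for even $p$, and more generally for problems with a low-degree polynomial potential. An unknown quadratic norm is handled in [2]. For $\ell_\infty$, a quasi-polynomial algorithm [21] was followed by a polynomial one due to OpenAI, presented in [13]. For an arbitrary metric given by a circuit, the problem is CLS-complete [11].

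These algorithms depend on the algebraic or combinatorial form of the norm. The complexity for more general norms is described as a major open question in [1, Appendix D], and is also raised in [15]. We know of no earlier bound for general smooth norms that is subexponential in both $n$ and $\log(1/\epsilon)$. A related open problem asks for an analogue of the ellipsoid method on Riemannian manifolds [9]. In both settings there is a smooth convex Lyapunov function, the squared distance to the solution, but it is not a polynomial.

Our method resembles Anderson acceleration ($\mathsf{AA}$) [3], which combines past residuals by least squares and never uses the norm in which $g$ contracts. Ouyang, Tao, Milzarek and Deng [17] globalize $\mathsf{AA}$ with two devices. They regularize the mixing coefficients with an adaptive weight proportional to a squared residual norm. They also use a nonmonotone trust-region test, which judges progress through a convex combination over the window. Our scheme has loosely similar features, acts on lifted residuals and is applied recursively.

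This settles the complexity of fixed-point computation under a smooth convex Lyapunov function. Let $\alpha$ be the Hölder exponent of its Hessian, and let $L\approx\log(1/\epsilon)$.

- For $\alpha>0$, the problem can be solved with $(nL)^{O(\alpha^{-1}\log L)}$ operations, without access to the Lyapunov function (Theorem 1).
- Already in dimension $O(\alpha^{-1}\log L)$, every randomized algorithm needs $L^{\Omega(\alpha^{-1}\log L)}$ evaluations.
- For $\alpha=0$ and $L=O(n^2)$, one needs $2^{\Omega(n)}$ evaluations. Both lower bounds follow from Theorem 2.

For the two open problems above, our answer is partial. We obtain quasi-polynomial time for smooth norms and for Hadamard manifolds, and we do not obtain polynomial time.

*Notations.* We write $\|\cdot\|$ for the Euclidean norm and the induced operator norm, and $\mathbb B_s(x)$ for the closed Euclidean ball. The space $\mathcal E$ consists of pairs $(b,H)$ with $b\in\mathbb R^n$ and $H$ a symmetric $n\times n$ matrix. It has dimension $N=n(n+3)/2$ and carries the inner product $\langle b,b'\rangle+\operatorname{tr}(HH')$ and the associated norm.

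## 2 Algorithm and Complexity Analysis

### 2.1 Adaptive Regularization for Nested Mixing

Let $V$ be the unknown Lyapunov function, with condition number $\kappa\ge1$ and Hölder exponent $\alpha\in(0,1]$. The precise conditions appear in Assumption 1. We call $d$ an *$R$-step at $x\in X$* if

$$\|d\|\le1,\qquad x+Rd\in X,\qquad\langle\nabla V(x),d\rangle\le-R/8.\tag{1}$$

A residual longer than $\epsilon$ provides an $\epsilon$-step. On a ball of radius $R$, the field $\nabla V$ is affine up to an error of order $R^{1+\alpha}$. Steps of that order are therefore descent directions for a single affine field. We will show that polynomially many of them can be mixed into an $R$-step.

To test a vector $r$ at a point $z$ against all affine fields, we use the *lifted residual*

$$\varphi(z,r):=\bigl(r,\tfrac12(rz^T+zr^T)\bigr)\in\mathcal E,\qquad\langle\varphi(z,r),(b,H)\rangle=\langle b+Hz,r\rangle.\tag{2}$$

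Ordinary $\mathsf{AA}$ mixes only the first component. Lifts of this kind are used in [2, 10, 22], and the idea of extracting a mixture from a sequence of failed models goes back to [18].

Given a window $\varphi_1,\dots,\varphi_t\in\mathcal E$ and weights $\lambda_i>0$, consider the regularized mixing problem

$$\min_{\nu\in\mathbb R^t}\ \Bigl\|\sum_{i\le t}\nu_i\varphi_i\Bigr\|^2+\sum_{i\le t}\lambda_i\bigl(\nu_i-\lambda_i^{-1/2}\bigr)^2 .$$

Its mixed residual $\theta_t=\sum_i\nu_i\varphi_i$ is

$$\theta_t=M_t^{-1}S_t,\qquad M_t:=I+\sum_{i\le t}\lambda_i^{-1}\varphi_i\varphi_i^T,\qquad S_t:=\sum_{i\le t}\lambda_i^{-1/2}\varphi_i.\tag{3}$$

We read $\theta_t=(b,H)$ as a quadratic model, which determines the next trial point.

Fix an integer $L\ge2$ and put $\delta:=2^{-3L-8}/n$. Let $k$ be the least positive integer with $2^{k/2}>(1+16k^2/\delta^2)^N$, so that $k=O(n^2(L+\log n))$. Put $\xi:=\delta/(16k)$. As in [17], the regularization weight is proportional to a squared residual norm. Here the norm adapts to the window:

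$$\lambda_t:=\max\bigl\{4k\,\varphi_t^TM_{t-1}^{-1}\varphi_t,\ \delta^2/4\bigr\}.\tag{4}$$

**Lemma 1.** *Suppose that $\|\varphi_t\|^2\le2$ and $\langle\varphi_t,\theta_{t-1}\rangle\le\xi$ at every step. Then $\lambda_t=\delta^2/4$ for some $t\le2k^2$. At the first such $t$, the convex hull of $\varphi_1,\dots,\varphi_t$ contains a point of norm at most $\delta/2$. Moreover, $\|\theta_i\|\le\sqrt k$ for all $i\le t$.*

The proof is in Appendix A. Given a scale $0<s\le2^L\epsilon$, define the trust-region radii

$$R_0:=(32\kappa)^{-1/\alpha}s,\qquad\sigma_j:=\tfrac12(R_j/R_0)^\alpha,\qquad R_{j+1}:=\sigma_jR_j.\tag{5}$$

Let $J$ be the first index with $R_J\le\epsilon$.

**Algorithm 1: Nested mixing, $\mathrm{Step}(j,a)$, for $0\le j\le J$ and $a\in X$.**

1. If $j=J$, evaluate $f(a)$. If $\|f(a)\|\le\epsilon$, halt the entire computation with output $a$. Otherwise return $f(a)/\|f(a)\|$.
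2. Put $Z:=\{z:\|z\|\le1,\ a+R_jz\in X\}$ and $\theta_0:=0$. For $t=1,2,\dots$, write $\theta_{t-1}=(b,H)$ and do the following.
   - (a) If $H$ is not positive semidefinite, choose a unit vector $v$ with $v^THv<0$ and put $\varphi_t:=(0,vv^T)$.
   - (b) Otherwise find $z_t\in Z$ with
   $$\langle b+Hz_t,\ z_t-w\rangle\le\xi\qquad\forall\,w\in Z.\tag{6}$$
   If $\|z_t\|\le\frac12$, *accept* $z_t$ and put $r_t:=-\sigma_j\,\mathrm{Step}(j+1,a+R_jz_t)$. If not, *reject* it and put $r_t:=z_t$. Put $\varphi_t:=\varphi(z_t,r_t)$.
   - (c) Compute $\lambda_t$ and $\theta_t$ by (4) and (3). Leave the loop if $\lambda_t=\delta^2/4$.
3. Find convex weights $\pi_i$ with $\|\sum_i\pi_i\varphi_i\|\le\delta$.
4. Let $\omega$ be the total weight of the rejected indices. Return $\omega^{-1}\sum_{i\text{ rejected}}\pi_iz_i$, or $0$ if $\omega=0$.

The scheme is nonmonotone: no trial point has to decrease $V$. Descent is certified only for the final convex combination.

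**Algorithm 2: Outer iteration.** The input is $x^0\in X$, the constants $\kappa,\alpha$, and $0<\epsilon\le D$. Put $L:=\lceil\log_2(4\kappa^2D/\epsilon)\rceil$, $x:=x^0$ and $\Delta:=\sqrt\kappa D$. Repeat the following *phase*.

1. If $\|f(x)\|\le\epsilon$, halt with output $x$.
2. Put $s:=\Delta/(10\sqrt\kappa)$ and define the radii by (5).
3. Perform the update $x\leftarrow x+\frac{R_0}{8\kappa}\mathrm{Step}(0,x)$ exactly $\lceil128\kappa\Delta^2/R_0^2\rceil$ times.
4. Replace $\Delta$ by $\Delta/2$.

We count operations on real numbers, including powers. Apart from linear algebra, the method solves two kinds of convex quadratic problems. Step 3 of Algorithm 1 is a problem over a simplex, and accuracy $\delta^2/2$ in the squared norm suffices. Condition (6) holds if $z_t$ minimizes $\langle b,z\rangle+\frac12z^THz$ over $Z$ to accuracy $\xi^2/(8\sqrt k)$. Indeed, moving the fraction $\xi/(4\sqrt k)$ of the way to a violating $w$ would gain more than that.

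For operation counts, we assume that this minimization over $Z$ costs $\operatorname{poly}(n,L)$. The ellipsoid method [14] achieves this when $X$ is $\mathbb R^n$ or a cube, for example. Our bounds on evaluations hold for every closed convex $X$.

### 2.2 Global Complexity Analysis

**Assumption 1.** There are $x^*\in X$ and $V\in C^1(\mathbb R^n)$ with $V(x^*)=0$ and $\nabla V(x^*)=0$ such that:

- (A.1) $V(g(x))\le V(x)$ for all $x\in X$.
- (A.2) $V$ is $C^2$ on $\mathbb R^n\setminus\{x^*\}$, with $I\preceq\nabla^2V\preceq\kappa I$ there.
- (A.3) For $x,y\in X$ with $0<\|x-y\|\le\frac12\|x-x^*\|$,
$$\|\nabla^2V(x)-\nabla^2V(y)\|\le\kappa\bigl(\|x-y\|/\|x-x^*\|\bigr)^\alpha .$$

**Remark 1.** The map $g$ need not be continuous. Condition (A.3) is scale invariant, so it admits squared norms, whose Hessians are generally discontinuous at the origin. On a bounded set, it also follows from ordinary Hölder continuity of $\nabla^2V$, after enlarging $\kappa$. For $\alpha=0$ it is implied by (A.2).

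We first show that Algorithm 1 is well defined, whether or not a Lyapunov function exists.

**Lemma 2.** *A call $\mathrm{Step}(j,a)$ makes at most $2k^2$ direct recursive calls. Any vector $d$ that it returns satisfies $\|d\|\le1$ and $a+R_jd\in X$. Furthermore, $\sigma_j\ge2^{-L-1}$ for $j<J$, and $J\le1+\alpha^{-1}\log_2(L+1)$.*

*Proof.* We use downward induction on $j$. For $j=J$ we have $R_J\le\epsilon<\|f(a)\|$, so $a+R_Jd$ lies on the segment $[a,g(a)]$.

Let $j<J$. In case (b) we have $z_t-r_t\in Z$. For a rejected point this vector is zero. For an accepted point, the claim follows from $\|z_t\|\le\frac12$, $\sigma_j\le\frac12$ and the induction hypothesis. Thus (2) and (6) give $\langle\varphi_t,\theta_{t-1}\rangle\le\xi$. In case (a) this inner product is negative. In both cases $\|\varphi_t\|^2\le2$. Lemma 1 now bounds the length of the loop and provides the weights in step 3. The returned vector lies in the convex set $Z$.

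For $j<J$ we have $\sigma_j\ge R_j/(2R_0)\ge2^{-L-1}$. On the other hand, (5) gives $\sigma_{j+1}=\sigma_j^{1+\alpha}$, so $\sigma_j=2^{-(1+\alpha)^j}$. Hence $(1+\alpha)^{J-1}\le L+1$. It remains to use $\log_2(1+\alpha)\ge\alpha$. ∎

The next result is the core of the analysis.

**Proposition 1.** *Let $x\in X$ and $\kappa\le2^L$. Suppose that $V$ is $C^2$ near $Y:=X\cap\mathbb B_s(x)$, and that for all $y,y'\in Y$*

$$I\preceq\nabla^2V(y)\preceq\kappa I,\quad\|\nabla V(y)\|\le2^L\epsilon,\quad\|\nabla^2V(y)-\nabla^2V(y')\|\le\kappa\Bigl(\frac{\|y-y'\|}{s}\Bigr)^{\alpha}.\tag{7}$$

*If every call of level $J$ made by $\mathrm{Step}(0,x)$ returns an $R_J$-step, then $\mathrm{Step}(0,x)$ returns an $R_0$-step $d$, and*

$$V\Bigl(x+\frac{R_0}{8\kappa}d\Bigr)\le V(x)-\frac{R_0^2}{128\kappa}.\tag{8}$$

*Proof.* The centers of all recursive calls lie within $\frac12\sum_jR_j\le R_0\le s$ of $x$, and hence in $Y$. We show by downward induction that each call $\mathrm{Step}(j,a)$ returns an $R_j$-step. Let $j<J$, write $R=R_j$ and $\sigma=\sigma_j$, and put

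$$\theta^*=(b^*,H^*):=\bigl(\nabla V(a)/R,\ \nabla^2V(a)\bigr).$$

Since $R>\epsilon$, we have $\|\theta^*\|\le2^L+\sqrt n\kappa\le n2^{L+1}$. Lemma 2 then gives

$$\delta\|\theta^*\|\le2^{-2L-7}\le\sigma^2/32.\tag{9}$$

**Step 1: The individual lifted residuals.** Let $z_t$ be accepted, and let $d_t$ be the $\sigma R$-step returned at $y=a+Rz_t$. By (7) and (5),

$$\|\nabla V(y)/R-b^*-H^*z_t\|\le\kappa(R/s)^\alpha=\sigma/16 .$$

Hence $\langle b^*+H^*z_t,d_t\rangle\le-\sigma/8+\sigma/16$. As $r_t=-\sigma d_t$, we obtain

$$\langle\varphi_t,\theta^*\rangle\ge\sigma^2/16 .$$

The same bound holds in case (a), because $v^TH^*v\ge1$. For a rejected point,

$$\langle\varphi_t,\theta^*\rangle=\langle b^*,z_t\rangle+z_t^TH^*z_t\ge\langle b^*,z_t\rangle+\tfrac14 .$$

**Step 2: The convex combination.** Let $d$ be the returned vector. Averaging these inequalities with the weights $\pi_t$ and using (9), we get

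$$\frac{\sigma^2}{32}\ge(1-\omega)\frac{\sigma^2}{16}+\omega\Bigl(\langle b^*,d\rangle+\frac14\Bigr).$$

This excludes $\omega=0$, and it gives $\langle b^*,d\rangle\le\sigma^2/16-\frac14\le-\frac18$. Together with Lemma 2, this proves (1).

Finally, take $j=0$. Taylor's formula bounds the change of $V$ in (8) by $-R_0^2/(64\kappa)+R_0^2/(128\kappa)$. ∎

**Theorem 1.** *Let Assumption 1 hold with $\alpha\in(0,1]$, and let $\|x^0-x^*\|\le D$. Then Algorithm 2 halts with an $\epsilon$-fixed point after at most*

$$(2\kappa)^{O(1/\alpha)}\,(nL)^{O(\alpha^{-1}\log L)}$$

*evaluations of $g$ and operations. The implied constants are absolute.*

*Proof.* By (A.2), $V$ is $1$-strongly convex and $\nabla V$ is $\kappa$-Lipschitz. In particular,

$$\tfrac12\|y-x^*\|^2\le V(y)\le\tfrac\kappa2\|y-x^*\|^2,\qquad\|\nabla V(y)\|\le\kappa\|y-x^*\|,\tag{10}$$

and therefore $\sqrt V$ is $\kappa$-Lipschitz. Strong convexity and (A.1) give

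$$\langle\nabla V(a),f(a)\rangle\le-\tfrac12\|f(a)\|^2 .$$

So every call of level $J$ either halts or returns an $R_J$-step.

We claim that $V(x)\le\Delta^2$ at the start of each phase. This holds initially. Consider an update that does not halt, from a point with $V(x)\le\Delta^2$.

**Case 1: $V(x)\ge\Delta^2/8$.** By (10), $\|x-x^*\|\ge5s$. Points of $Y$ are thus at distance at least $4s$ from $x^*$ and at most $2s$ from each other. So (A.3) implies the last condition in (7). Moreover, $\|\nabla V\|\le\kappa(\sqrt2\Delta+s)\le2^L\epsilon$ on $Y$. Proposition 1 shows that $V$ decreases by at least $R_0^2/(128\kappa)$.

**Case 2: $V(x)<\Delta^2/8$.** The update has length at most $s/(8\kappa)$. Afterwards $\sqrt V\le\Delta/\sqrt8+\Delta/80<\Delta/2$.

Consequently, once $V(x)\le\Delta^2/4$ holds, it persists throughout the phase. The number of updates in a phase is large enough that it must eventually hold. This proves the claim.

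By (A.1) and (10), $\|f(x)\|\le2\sqrt2\Delta$ at the start of a phase. Hence the algorithm halts after at most $L$ complete phases. Each has $\lceil12800\kappa^2(32\kappa)^{2/\alpha}\rceil$ updates. By Lemma 2, each update costs at most $(2k^2)^J\operatorname{poly}(n,L)$. ∎

**Remark 2.** Solving subproblems on balls where the Hessian is nearly constant is familiar from [5]. Here neither $V$ nor its derivatives can be evaluated. The recursion is possible because the output of one level satisfies the same condition (1) as its input.

### 2.3 Lower Complexity Bounds

We now show that the cost of the recursion is unavoidable. The construction forces nested searches, in the spirit of the lower bound for Tarski fixed points in [12]. It uses the shifted grids of [7]. We require an algorithm to evaluate $g$ at its output, which costs at most one more evaluation.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $\alpha\in[0,1]$, let $2\le m\le n$ and $B\ge2$ be integers, and let*

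$$\log_2(1/\epsilon)\ge Cm(1+\alpha)^m(Bm+\log_2n).\tag{11}$$

*Suppose that a randomized algorithm uses at most $T$ evaluations. Suppose also that it finds an $\epsilon$-fixed point with probability at least $\frac12$ for every continuous self-map of $X=[-1,1]^n$ that satisfies Assumption 1 with $\kappa=3$. Then $T\ge B^{m-1}/(m+1)$.*

*Proof.* We construct a random Lyapunov function, then a map that reveals little about it, and finally count what a run can learn.

**Step 1: The Lyapunov function.** Fix a smooth $\chi\ge0$ supported in $(-1,1)$ with $\sum_{i\in\mathbb Z}\chi(t-i)=1$. Fix a smooth compactly supported $\psi$ with $\psi(t)=t$ on $[-1,1]$. With a constant $C_1\ge1$ specified below, put $\ell_1:=1$ and, for $1\le j\le m$,

$$A_j:=\frac{\ell_j^{1+\alpha}}{8C_1n^4},\qquad\tau_j:=2^{-(4B+1)(m+1)}A_j,\qquad\ell_{j+1}:=\frac{\tau_j}{8(m+1)} .$$

Then $\log_2\ell_{j+1}^{-1}=(1+\alpha)\log_2\ell_j^{-1}+O(Bm+\log n)$. For large $C$, condition (11) therefore implies $\epsilon\le\ell_{m+1}$.

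Let the variables $U_{j,\mu}$ be independent and uniform on $[-1,1]$. Define

$$c_j(x):=A_j\sum_{\mu\in\mathbb Z^{j-1}}U_{j,\mu}\prod_{i<j}\chi(x_i/\ell_j-\mu_i),\qquad W_j(x):=\ell_j\,c_j(x)\,\psi(x_j/\ell_j).$$

Here $c_1$ is a constant, and $|c_j|\le A_j$. Let $V(x):=\|x\|^2-2\sum_{j\le m}W_j(x)$, shifted to have minimum zero.

When we differentiate these sums, the undifferentiated factors $\chi$ sum to one. We can therefore choose $C_1$, depending only on $\chi$ and $\psi$, such that:

- every partial derivative of $W_j$ of order $q\in\{1,2,3\}$ is at most $C_1A_j\ell_j^{1-q}$ in absolute value;
- every first partial derivative of $c_j$ is at most $C_1A_j/\ell_j$ in absolute value.

It follows that $I\preceq\nabla^2V\preceq3I$ and that the minimizer $x^*$ lies in $X$. For $t=\|x-y\|>0$,

$$\|\nabla^2V(x)-\nabla^2V(y)\|\le4n^2C_1\sum_{j\le m}\frac{A_j}{\ell_j}\min\Bigl\{1,\frac t{\ell_j}\Bigr\}\le\frac{t^\alpha}{2n}.$$

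Since $\|x-x^*\|\le2n$ on $X$, conditions (A.2) and (A.3) hold.

Put $e_j(x):=x_j-c_j(x)$. This function depends only on $x_1,\dots,x_j$, and it is $2$-Lipschitz in the maximum norm. We claim that

$$\pm e_j(x)\ge\tau_j\quad\Longrightarrow\quad\pm\partial_jV(x)\ge\tau_j.\tag{12}$$

Indeed,

$$\partial_jV(x)=2\bigl[x_j-c_j(x)\psi'(x_j/\ell_j)\bigr]-2\sum_{i>j}\partial_jW_i(x),$$

and the last term is at most $\ell_{j+1}\le\tau_j$ in absolute value. Suppose that $e_j(x)\ge\tau_j$. If $|x_j|\le\ell_j$, the bracket equals $e_j(x)$. Otherwise $x_j>\ell_j$, and the bracket is at least $\ell_j-C_1A_j\ge\tau_j$. The other sign is symmetric.

**Step 2: The map.** A *cell of level $j$ and color $i\in\{0,\dots,m\}$* is a cube

$$Q=\frac{\tau_j}2\Bigl(\mu+\frac{i}{m+1}\mathbf 1+[0,1]^j\Bigr),\qquad\mu\in\mathbb Z^j .$$

Its *weight* at $x$ is

$$\beta_Q(x):=\max\bigl\{0,\ \operatorname{dist}_\infty\bigl((x_1,\dots,x_j),\mathbb R^j\setminus Q\bigr)-\ell_{j+1}\bigr\}.$$

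Parallel grid hyperplanes of different colors are at least $4\ell_{j+1}$ apart. Each of the $j\le m$ coordinates thus excludes at most one color. Hence between $1$ and $m+1$ cells of level $j$ have positive weight at $x$. We also have the following separation property:

> (S) If two distinct cells of level $j$ and equal color have positive weight at $x$ and $y$, respectively, then $|x_i-y_i|>2\ell_{j+1}$ for some $i\le j$.

Label a cell of level $j$ by the sign of $e_j$ at its center if $|e_j|\ge2\tau_j$ there, and by $0$ otherwise. The oscillation of $e_j$ on a cell is at most $\tau_j$. So $\pm e_j\ge\tau_j$ on a cell with label $\pm1$, and $|e_j|\le3\tau_j$ on a cell with label $0$. In particular, cells of level $j$ with opposite nonzero labels are disjoint.

Let $u_j(x)\in[-1,1]$ be the average of the labels of level $j$ with weights $\beta_Q(x)$. This function is continuous, and

$$\pm u_j(x)>0\ \Rightarrow\ \pm e_j(x)\ge\tau_j,\qquad|u_j(x)|<1\ \Rightarrow\ |e_j(x)|\le3\tau_j.\tag{13}$$

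Define $g(x):=x+f(x)$, where $f_j:=0$ for $j>m$ and

$$f_j(x):=-\frac{\tau_m}{2}\,u_j(x)\prod_{j<i\le m}\bigl(1-|u_i(x)|\bigr)\qquad(j\le m).$$

Telescoping gives

$$\|f(x)\|_1=\frac{\tau_m}2\Bigl(1-\prod_{j\le m}\bigl(1-|u_j(x)|\bigr)\Bigr).\tag{14}$$

By (13), $g_j(x)$ lies between $x_j$ and $c_j(x)$ for $j\le m$, so $g$ maps $X$ into itself. By (12)–(14),

$$V(g(x))-V(x)\le-\tau_m\|f(x)\|_1+\tfrac32\|f(x)\|_1^2\le0 .$$

This is (A.1).

**Step 3: Counting.** Say that a query $x$ *opens* a cell $Q$ of level $j$ if $\beta_Q(x)>0$ and $|u_i(x)|<1$ for all $i>j$. The answer $g(x)$ is determined by the labels of the cells that $x$ opens. Let $N_j$ be the number of distinct cells of level $j$ opened during the run. Then $N_m\le(m+1)T$.

An $\epsilon$-fixed point has $\|f\|_1\le\sqrt m\,\epsilon<\tau_m/2$. By (14), all $|u_j|$ are less than $1$ there. Hence success implies $N_1\ge1$.

For $2\le j\le m$, let $\mathcal F_j$ be the event that $N_{j-1}\ge B^{j-2}$ but $N_j<B^{j-1}$. Condition on the randomness of the algorithm and on all $U_{i,\mu}$ with $i\ne j$. This fixes every label outside level $j$. The run is now determined by the labels of the opened cells of level $j$, listed in order of first opening, with ties broken by color. So fewer than $3^{B^{j-1}}$ possible runs have $N_j<B^{j-1}$.

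Fix one such run with $N_{j-1}\ge B^{j-2}$. At least $B^{j-2}/(m+1)$ of its opened cells of level $j-1$ share a color. For each of them, choose a query that opens it. These queries are now deterministic points. By (13), the run can occur only if $|x_j-c_j(x)|\le3\tau_j$ at every one of them.

By (S), the values of $c_j$ at these points depend on disjoint sets of variables $U_{j,\mu}$, so they are independent. At each point, one variable has a coefficient of at least $2^{1-m}A_j$. Each of the required inequalities therefore has probability at most

$$3\cdot2^{m-1}\tau_j/A_j\le2^{-4B(m+1)} .$$

The fixed run thus has probability at most $2^{-4B^{j-1}}$. A union bound gives $\Pr(\mathcal F_j)\le(3/16)^{B^{j-1}}$.

These probabilities sum to less than $\frac12$. With positive probability, the algorithm therefore succeeds while no $\mathcal F_j$ occurs. In that case $N_m\ge B^{m-1}$, which proves the theorem. ∎

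**Corollary 1.** *Let $X=[-1,1]^n$, $\kappa=3$, $x^0=0$ and $D=\sqrt n$.*

1. *Fix $\alpha\in(0,1]$ and $c\ge1$. For all sufficiently large $L$ and $\alpha^{-1}\log_2L\le n\le L^c$, the deterministic and randomized evaluation complexities under Assumption 1 are both $L^{\Theta(\alpha^{-1}\log L)}$.*
2. *For $\alpha=0$, at least $2^{n-1}/(n+1)$ evaluations are needed at some accuracy $\epsilon=2^{-O(n^2)}$.*

*Proof.* In part 1, Theorem 1 gives the upper bound. For the lower bound, take $m=\lfloor(\ln L)/(4\alpha)\rfloor$ and $B=\lfloor\sqrt L\rfloor$. The right-hand side of (11) is then $O(L^{3/4}\log^2L)$, while the left-hand side is $L-O(\log L)$. For part 2, take $m=n$ and $B=2$. ∎

## 3 Applications

### 3.1 Nonexpansive Maps in Smooth Norms

Call a norm $\mathcal N$ *$(\kappa,\alpha)$-regular* if, after rescaling, $h:=\mathcal N^2$ is $C^2$ away from the origin and all Euclidean unit vectors $u,v$ satisfy

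$$I\preceq\nabla^2h(u)\preceq\kappa I,\qquad\|\nabla^2h(u)-\nabla^2h(v)\|\le\kappa\|u-v\|^\alpha .$$

By compactness, every norm that is $C^3$ away from the origin and has a positively curved unit sphere is $(\kappa,1)$-regular for some $\kappa$. Appendix B gives examples with explicit constants.

**Corollary 2.** *Fix $\alpha\in(0,1]$. Let $g:X\to X$ be nonexpansive in an unknown $(\kappa,\alpha)$-regular norm, with a fixed point $x^*\in\mathbb B_D(x^0)$. Then an $\epsilon$-fixed point can be computed deterministically with $\operatorname{poly}(\kappa)(nL)^{O(\log L)}$ evaluations and operations, where $L=O(\log(2\kappa D/\epsilon))$.*

*Proof.* Take $V(x)=h(x-x^*)$. Conditions (A.1) and (A.2) are immediate. The Hessian of $h$ is homogeneous of degree zero, and

$$\Bigl\|\frac y{\|y\|}-\frac{y'}{\|y'\|}\Bigr\|\le\frac{2\|y-y'\|}{\|y\|}.$$

So (A.3) holds with $2\kappa$ in place of $\kappa$, and Theorem 1 applies. ∎

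If $g$ contracts with factor $q<1$, then $\mathcal N(x-x^*)\le\mathcal N(f(x))/(1-q)$. The fixed point itself can therefore be approximated at a cost that is also quasi-polynomial in $\log\frac1{1-q}$.

### 3.2 Geodesically Convex Minimization

Criscitiello, Martínez-Rubio and Boumal [9] ask for a deterministic method for geodesically convex minimization with cost polynomial in $n$ and $\log(1/\epsilon)$. They give one for constant curvature. For general Hadamard manifolds, [19] bounds the number of queries without an efficient implementation.

Let $\mathcal M$ be an $n$-dimensional Hadamard manifold. Let $F:\mathcal M\to\mathbb R$ be geodesically convex and $1$-Lipschitz, with a minimizer $x^*$ within distance $1$ of $x^0$. Put

$$V_x(v):=\operatorname{dist}(\exp_xv,\,x^*)^2 .$$

Let $\kappa\ge2$ be a known bound on the second and third derivatives of $V_x$, for $\operatorname{dist}(x,x^*)\le1$ and $\|v\|\le1$. A finite bound exists by compactness. We assume access to values and subgradients of $F$, and to $\exp$ and its differential in orthonormal frames.

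**Corollary 3.** *Let $0<\epsilon\le1$ and $L=\lceil\log_2(4\kappa/\epsilon)\rceil$. A point $y$ with $F(y)\le F(x^*)+\epsilon$ can be found deterministically with $\kappa^5(nL)^{O(\log L)}$ oracle calls and operations.*

*Proof.* At the current point $x$, run Algorithm 1 from the origin of $X=T_x\mathcal M$, with $\alpha=1$ and $s=1/\kappa$. Replace its first step as follows. At $v$, query $F$ and a subgradient $p$ at $y=\exp_xv$, and return $-(D\exp_x(v))^{-1}p$. After the top call returns $d$, move to $\exp_x(R_0d/(8\kappa))$. In the end, output the best queried point.

We use three standard facts about Hadamard manifolds [4, 9]:

- $\nabla^2V_x(0)\succeq2I$;
- $D\exp_x(v)$ does not shorten vectors;
- the gradient of $\operatorname{dist}(\cdot,x^*)^2$ at $y$ is $-2\exp_y^{-1}x^*$.

By the second fact, the returned vectors have norm at most $1$, so Lemma 2 remains valid. While $\operatorname{dist}(x,x^*)\le1$, we have $\nabla^2V_x\succeq I$ and $\|\nabla V_x\|\le3$ on $\mathbb B_s(0)$. So (7) holds.

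Suppose that no queried point is $\epsilon$-optimal. The subgradient inequality gives

$$\bigl\langle\nabla V_x(v),-(D\exp_x(v))^{-1}p\bigr\rangle=2\langle p,\exp_y^{-1}x^*\rangle<-2\epsilon .$$

So all calls of level $J$ return $R_J$-steps. Since $R_0=1/(32\kappa^2)$, inequality (8) shows that each move decreases $\operatorname{dist}(x,x^*)^2$ by at least $2^{-17}\kappa^{-5}$. This cannot happen more than $2^{17}\kappa^5$ times. ∎

## 4 Conclusions

Nested, adaptively regularized Anderson mixing computes fixed points in quasi-polynomial time whenever a strongly convex Lyapunov function with a Hölder continuous Hessian exists. In the range of Corollary 1, the bound is optimal up to the constant in the exponent, and the Hölder condition cannot be dropped. The result is a complexity bound, and we make no claim about practical speed.

Our hard instances are not constructed to be nonexpansive in a norm. Polynomial time therefore remains possible in Corollaries 2 and 3, but Theorem 2 shows that a proof must use more than Assumption 1. Norms with corners or degenerate curvature are not covered.

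## Appendix A: Proof of Lemma 1

The argument adapts the determinant potential of [6, 16].

If $\lambda_t>\delta^2/4$, then $\det M_t=(1+\frac1{4k})\det M_{t-1}$. If this held for all $t\le2k^2$, we would have $\det M_{2k^2}\ge2^{k/2}$. But every eigenvalue of $M_{2k^2}$ is at most $1+16k^2/\delta^2$, which contradicts the choice of $k$. Let $t\le2k^2$ be the first index with $\lambda_t=\delta^2/4$.

Put $E_i:=S_i^TM_i^{-1}S_i$. Since $M_i\succeq M_{i-1}$, we have

$$E_i\le E_{i-1}+2\lambda_i^{-1/2}\langle\varphi_i,\theta_{i-1}\rangle+\lambda_i^{-1}\varphi_i^TM_{i-1}^{-1}\varphi_i\le E_{i-1}+\frac1{2k}.$$

Hence $\|\theta_i\|^2\le E_i\le k$ for all $i\le t$.

Suppose that the convex hull of the window has distance $\gamma>0$ from the origin. There is then a unit vector $u$ with $\langle\varphi_i,u\rangle\ge\gamma$ for all $i\le t$. Put $y_i:=\lambda_i^{-1/2}\langle\varphi_i,u\rangle>0$ and $U:=(u^TM_tu)^{1/2}$. The Cauchy–Schwarz inequality and (4) give

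$$y_i\le\frac U{2\sqrt k},\qquad\sum_{i\le t}y_i=\langle S_t,u\rangle\le\sqrt k\,U .$$

Thus $U^2=1+\sum_iy_i^2\le1+U^2/2$, so $U\le\sqrt2$. Finally, $2\gamma/\delta\le y_t\le1$. ∎

## Appendix B: Verification of Regularity for Mixed Norms

Let $p>3$ be real, and let the matrix $G$ satisfy $\|x\|/\rho\le\|Gx\|_p\le\|x\|$ for all $x$. Consider

$$h(x)=\mathcal N(x)^2=\|x\|^2+\|Gx\|_p^2 .$$

By Hölder's inequality, the derivatives of $y\mapsto\|y\|_p^2$ of order $i=2,3$ are bounded by $C_p\|y\|_p^{2-i}$, as multilinear forms on $\ell_p$. Hence $2I\preceq\nabla^2h\preceq(2+C_p)I$, and the third derivative of $h$ is at most $C_p\rho$ on the Euclidean unit sphere. Integration along great circles shows that $\mathcal N$ is $(O_p(\rho),1)$-regular.

The constant does not depend on the number of rows of $G$. The algorithm needs only an upper bound on this constant, and no other knowledge of $G$ or $p$.
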